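\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\bR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\Aa}{\mathbf a}
\newcommand{\cc}{\mathbf c}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rdiv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Free boundaries for a $p$-Laplacian system]{Regular and singular free boundaries for the $p$-Laplacian weakly coupled system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
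We study minimizers of the Bernoulli functional for a weakly coupled $p$-Laplacian system. For every $1<p<\infty$, the positivity set is locally NTA and the free boundary is $C^{1,\beta}$ outside a closed set of Minkowski dimension less than $n-2$. For $p$ near $2$ this set is empty up to dimension six. The last statement fails for large $p$, even for one equation: we construct a singular minimizing cone in $\bR^6$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
Let $\Omega\subset\bR^n$ be open, $n\ge2$, and let $1<p<\infty$. We study local minimizers of
\[
J(\uu)=\int_\Omega\sum_{i=1}^m|\nabla u^i|^p+Q^p\chi_{\{|\uu|>0\}}\,dx
\]
among maps $\uu\in W^{1,p}(\Omega;\bR^m)$ with nonnegative components and given boundary values. The weight $Q\in C^{0,\beta}$, $0<\beta<1$, lies between two positive constants.

The scalar problem goes back to Alt and Caffarelli \cite{AC} for $p=2$, and to Danielli and Petrosyan \cite{DP} for other $p$. When $p=2$, singularities first occur in dimension seven. The example is due to De Silva and Jerison \cite{DJ}. Singularities were excluded for $n\le4$ in \cite{AC,CJK,JS}, and for $n=5,6$ in the recent preprint \cite{OAI}. For general $p$, with $m=1$ and constant $Q$, De Rosa, Neumayer and Yu \cite{DNY} have shown that the singular set is empty in the plane and otherwise has Hausdorff dimension below $n-2$.

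Systems with $p=2$ are treated in \cite{CSY,MTV,DT}. The functional $J$ was introduced by Fotouhi and Shahgholian \cite{FS}. Their Theorem 7.5 gives $C^{1,\alpha}$ regularity near a regular point, assuming that the positivity set is non-tangentially accessible (NTA). For $p$ close to $2$, their Theorem 7.6 removes this assumption and excludes singular points when $n\le4$. The obstacle for other $p$ is that there is no Alt--Caffarelli--Friedman formula.

We prove the following (Theorems \ref{thm:main} and \ref{thm:cone}).
\begin{itemize}
\item For \emph{every} $1<p<\infty$, the positivity set is NTA near every free boundary point, and the regular part of the free boundary is $C^{1,\beta}$.
\item For every $1<p<\infty$, the singular set is empty if $n=2$, and has Minkowski dimension at most $n-2-\eta$ if $n\ge3$, where $\eta=\eta(n,m,p)>0$.
\item For $p$ near $2$, the singular set is empty if $n\le6$.
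\item For all large $p$, there is a singular minimizing cone in $\bR^6$.
\end{itemize}
Thus the natural conjecture, that the regularity theory of the case $p=2$ holds for all $p$, is false. The critical dimension depends on $p$. We know of no earlier singular minimizer for the $p$-Laplacian with $p\ne2$.

Two questions are not settled here. We do not decide whether singular points occur for $n=3,4,5$ and $p$ away from $2$. Nor do we prove that every global minimizer is a multiple of a scalar one.

In place of the monotonicity formula we use a maximum principle for a function of two points, a device familiar from \cite{Kor}. Connectedness of global minimizers then yields the NTA property as in \cite{DET}. The improvement of flatness follows De Silva's method \cite{DS}; see \cite{DT,MaTV} for systems. To bound the singular set we compare a minimizer with its translates, an idea from \cite{SV,CSV}, which avoids the continuity argument of \cite{DNY}. Our cone has the symmetry of the one in \cite{DJ}. Its minimality is proved by a calibration in the spirit of \cite{ABD}, built for a limit problem as $p\to\infty$.

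\subsection{Notation}
We write $|\Aa|_p=(\sum|a_i|^p)^{1/p}$ and
\[
\Omega_\uu=\{|\uu|>0\},\qquad\Gamma_\uu=\Omega\cap\partial\Omega_\uu,\qquad d=\operatorname{dist}(\cdot,\{\uu=0\}).
\]
Set $q=(p-1)^{-1/p}Q$ and, for $x\in\Gamma_\uu$,
\[
\uu_{x,r}(y)=\frac{\uu(x+ry)}{r\,q(x)}.
\]
A \emph{blow-up} at $x$ is a limit of $\uu_{x,r_j}$ with $r_j\to0$. A \emph{half-plane solution} is a map $(x\cdot e)_+\Aa$ with $|e|=1$, $a_i\ge0$ and $|\Aa|_p=1$. A free boundary point is \emph{regular} if some blow-up there is a half-plane solution, and \emph{singular} otherwise. The two sets are denoted by $\cR_\uu$ and $\cS_\uu$.

Let $\cM_\delta=\cM_\delta(p)$ be the class of absolute minimizers in $B_{1/\delta}$ with $0\in\Gamma_\uu$ and $\|q-1\|_{C^{0,\beta}}\le\delta$. Elements of $\cM_0$ are called \emph{global minimizers}. A local minimizer is an absolute minimizer in small balls. Hence, given $\delta>0$ and $K\Subset\Omega$, we have $\uu_{x,r}\in\cM_\delta$ for all $x\in\Gamma_\uu\cap K$ and all small $r$.

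Before Section \ref{sec:cone}, constants depend on $n,m,\beta$ and, locally uniformly, on $p$. We write $a\approx b$ if $ca\le b\le Ca$.

\subsection{Plan of the paper}
Section \ref{sec:basic} recalls the basic estimates. Section \ref{sec:NTA} contains the two-point lemma (Lemma \ref{lem:two}) and the NTA property (Theorem \ref{thm:NTA}). Flat free boundaries are treated in Section \ref{sec:flat}. In Section \ref{sec:FB} we estimate the singular set and prove the regularity theorem (Theorem \ref{thm:main}). Section \ref{sec:cone} is devoted to the singular cone (Theorem \ref{thm:cone}), whose calibration is constructed in Appendix \ref{sec:app}.

\section{Basic properties of minimizers}\label{sec:basic}

The following facts are taken from \cite[Sections 2--4, Section 6 and Lemma B.1]{FS}. For the uniformity in $p$, needed only in Theorem \ref{thm:main}(iv), see the proof of \cite[Proposition A.3]{FS}.

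\begin{proposition}\label{prop:basic}
Let $\uu\in\cM_\delta$, $\delta\le1/2$, $x\in\Gamma_\uu$ and $B_{4r}(x)\subset B_{1/\delta}$.
\begin{enumerate}[(a)]
\item Each $u^i$ is $p$-subharmonic. In each component of $\Omega_\uu$ it is $p$-harmonic, and either positive or identically zero.
\item In $B_r(x)$ we have $|\nabla\uu|\le C$ and $|\uu|\approx d$. Moreover $\sup_{B_r(x)}|\uu|\ge cr$.
\item $|B_r(x)\cap\{\uu=0\}|\ge cr^n$ and $|\Gamma_\uu|=0$.
\item If $\uu_j\in\cM_{\delta_j}(p_j)$ with $\delta_j\to0$ and $p_j\to p$, then a subsequence converges locally uniformly to some $\uu\in\cM_0(p)$. The free boundaries converge locally in Hausdorff distance, and $\uu_j$ eventually vanishes on each compact subset of the interior of $\{\uu=0\}$.
\item If $(x\cdot e)_+\Aa\in\cM_0$ with $|e|=1$, then $|\Aa|_p=1$.
\item Let $v\ge0$ be Lipschitz in $B_1^+$, $p$-harmonic where positive, and $v(0)=0$. If $v=0$ on $\{x_n=0\}$, or if $v>0$ in $B_1^+$, then $v=ax_n+o(|x|)$ for some $a\ge0$.
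\end{enumerate}
\end{proposition}

We also use that $p$-harmonic functions are $C^{1,\alpha}$ and are smooth where the gradient does not vanish. In particular, the convergence in (d) is $C^2$ for the $i$-th component on compact subsets of $\Omega_\uu\cap\{\nabla u^i\ne0\}$.

\section{Connectedness and non-tangential accessibility}\label{sec:NTA}

\begin{lemma}\label{lem:two}
Let $u,v\ge0$ be Lipschitz on $\bR^n$, $p$-harmonic where positive, and not identically zero. Suppose $uv=0$. Then there are $z_j\in\bR^n$, $r_j>0$, a unit vector $e$ and $a,b>0$ such that, locally uniformly,
\[
r_j^{-1}u(z_j+r_jx)\to a(x\cdot e)_+,\qquad r_j^{-1}v(z_j+r_jx)\to b(-x\cdot e)_+ .
\]
\end{lemma}

\begin{proof}
If $u(x)v(y)>0$, then $u(y)=v(x)=0$. Hence
\[
\theta=\sup_{x\ne y}\frac{u(x)v(y)}{|x-y|^2}
\]
is positive and finite. Take a maximizing sequence $(x_j,y_j)$, and rescale with $z_j=(x_j+y_j)/2$ and $r_j=|x_j-y_j|/2$. Along a subsequence we obtain limits, again called $u$ and $v$. They satisfy the hypotheses, and $u(x)v(y)\le\theta|x-y|^2$ with equality at some pair $(e,-e)$, $|e|=1$.

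Put $f=\log u$, $g=\log v$, $\omega=(x-y)/|x-y|$ and
\[
\Phi(x,y)=f(x)+g(y)-2\log|x-y|.
\]
At any maximum point of $\Phi$,
\begin{equation}\label{eq:crit}
\nabla f(x)=-\nabla g(y)=2\omega/|x-y| ,
\end{equation}
so $\Phi$ is smooth nearby. With $a(\xi)=I+(p-2)\xi\otimes\xi/|\xi|^2$, the function $f$ solves
\[
\tr\big(a(\nabla f)D^2f\big)=-(p-1)|\nabla f|^2,
\]
and so does $g$. Let $\Pi$ be the projection onto $\omega^\perp$, and consider the vector fields
\[
Y_0=\sqrt{p-1}\,(\omega,-\omega),\qquad Y_i=(\Pi e_i,\Pi e_i),\quad1\le i\le n .
\]
Then
\[
\sum_{i=0}^nD^2\Phi(Y_i,Y_i)=\tr\big(a(\omega)D^2f\big)+\tr\big(a(\omega)D^2g\big)+\frac{8(p-1)}{|x-y|^2}.
\]
If \eqref{eq:crit} holds, each trace equals $-4(p-1)/|x-y|^2$, and the right side vanishes. In general the errors in \eqref{eq:crit} are the components of $\nabla\Phi$. By Taylor's formula,
\[
\sum_iY_i^2\Phi+Y\Phi=0
\]
near the maximum point, for a smooth vector field $Y$. Bony's maximum principle \cite[Th\'eor\`eme 3.1]{Bony} states that the maximum of a solution of such an equation propagates along the integral curves of each $Y_i$.

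Let $\bar x$ be the reflection of $x$ across $e^\perp$. The flows of the $Y_i$ preserve the set of pairs $(x,\bar x)$ with $x\cdot e>0$, and they move $x$ in all directions. Therefore
\[
\{x:\ x\cdot e>0,\ u(x)v(\bar x)=4\theta(x\cdot e)^2\}
\]
is open. It is also nonempty and relatively closed, so it is the whole half-space. Now \eqref{eq:crit} reads $\nabla\log u=e/(x\cdot e)$, which gives $u=a\,x\cdot e$ in $\{x\cdot e>0\}$. In the same way $v=-b\,x\cdot e$ in $\{x\cdot e<0\}$. Since $uv=0$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:conn}
If $\uu\in\cM_0$, then $\Omega_\uu$ is connected.
\end{proposition}

\begin{proof}
Suppose that $\Omega_1$ and $\Omega_2$ are two components. Choose $i,l$ with $u^i>0$ in $\Omega_1$ and $u^l>0$ in $\Omega_2$, and apply Lemma \ref{lem:two} to $u^i\chi_{\Omega_1}$ and $u^l\chi_{\Omega_2}$. For large $j$, the segment joining $z_j\pm r_je$ contains a free boundary point $x_j$. A subsequence of $\uu_{x_j,r_j}$ converges to a global minimizer whose zero set lies in a hyperplane. This contradicts Proposition \ref{prop:basic}(c).
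\end{proof}

\begin{definition}
The set $\Omega_\uu$ is \emph{NTA with constant $M$} in $B_r(x)$, $x\in\Gamma_\uu$, if:
\begin{enumerate}[(i)]
\item both $B_r(x)\cap\Omega_\uu$ and $B_r(x)\setminus\Omega_\uu$ contain a ball of radius $r/M$;
\item any $x_1,x_2\in B_r(x)\cap\Omega_\uu$ are joined in $\Omega_\uu$ by a curve of length at most $M|x_1-x_2|$, each point $y$ of which cuts off a subarc of length at most $Md(y)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:NTA}
There is $M$ with the following property. For each $R\ge1$ there is $\delta>0$ such that, if $\uu\in\cM_\delta$, then $\Omega_\uu$ is NTA with constant $M$ in every $B_r(x)$ with $x\in\Gamma_\uu\cap B_R$ and $r\le R$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:basic}(c), a global minimizer vanishes in some ball inside $B_1$, and it is nonzero in another. Compactness and rescaling give (i), with some constant $M_0$.

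We claim that for each $\theta>0$ there are $M_1$ and $\delta_1>0$ such that, for $\uu\in\cM_{\delta_1}$, any two points of $B_1\cap\{d\ge\theta\}$ are joined by a curve of length at most $M_1$ on which $d\ge1/M_1$. Otherwise take counterexamples with $M_1\to\infty$ and $\delta_1\to0$, and pass to the limit. By Proposition \ref{prop:conn}, the two limit points are joined by a polygonal path in the limit positivity set. A fixed neighborhood of this path lies in the positivity sets of all late terms of the sequence, a contradiction.

Now let $\rho=|x_1-x_2|$. If $\rho\le\frac12\max_id(x_i)$, the segment satisfies (ii). Otherwise let $y_i\in\Gamma_\uu$ be nearest to $x_i$. Take the centers of the interior balls given by (i) in $B_{2^ld(x_i)}(y_i)$, for $l=0,1,\dots$, stopping when the radius is comparable to $\rho$. Starting from $x_i$, join consecutive points by the rescaled claim, and then join the last points of the two chains. The claim is used with one value $\theta=\theta(M_0)$. Along each chain the lengths of the pieces, and their distances to $\Gamma_\uu$, are comparable to $2^ld(x_i)$. This gives (ii).
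\end{proof}

\section{Flat free boundaries}\label{sec:flat}

\begin{definition}
We call $\uu$ \emph{$\e$-flat} in direction $e$ if there are $c_i\ge0$ with $|\cc|_p=1$ such that
\[
c_i(x\cdot e-\e)_+\le u^i\le c_i(x\cdot e+\e)_+\quad\text{in }B_1,\qquad i=1,\dots,m .
\]
\end{definition}

Each component is thus controlled relative to its own size, however small that may be.

\begin{lemma}\label{lem:entry}
Suppose $\uu_j\in\cM_{\delta_j}(p_j)$, with $\delta_j\to0$ and $p_j\to p$, converges to a half-plane solution $(x_n)_+\Aa$. Then $\uu_j$ is $\e_j$-flat with $\e_j\to0$.
\end{lemma}

\begin{proof}
Fix $R$ and let $j$ be large. Theorem \ref{thm:NTA} and Harnack's inequality give
\[
u^i_j\le Cd^{-N}u_j^i(e_n)\quad\text{in }\Omega_{\uu_j}\cap B_{2R}.
\]
The free boundaries are uniformly porous, so a small negative power of $d$ has bounded integral over this set. The local maximum estimate for $p$-subharmonic functions holds with every positive exponent \cite{HKM}. Hence $u_j^i\le C(R)u_j^i(e_n)$ in $B_R$.

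If $u^i_j(e_n)=0$, this component vanishes in $B_R$. The remaining quotients $u_j^i/u_j^i(e_n)$ are locally uniformly H\"older continuous, by the exterior corkscrew condition. Any limit $v$ is positive and $p$-harmonic in $\{x_n>0\}$, vanishes elsewhere, and has $v(e_n)=1$. The boundary Harnack inequality for a flat boundary \cite{AKSZ} gives $v\le Cx_n$ in $\{x_n>0\}$. The odd reflection of $v$ is then an entire $p$-harmonic function of linear growth, so $v=(x_n)_+$.

Finally, $u^i_j(e_n)\to a_i$ and $\Omega_{\uu_j}\cap B_1\subset\{x_n>-o(1)\}$. So we may take $\cc=\uu_j(e_n)/|\uu_j(e_n)|_p$.
\end{proof}

The next lemma is a form of \cite[Lemma 7.2]{FS}.

\begin{lemma}\label{lem:visc}
Let $x_0\in\Gamma_\uu$, let $\psi$ be smooth with $\psi(x_0)=0$ and $\nabla\psi(x_0)\ne0$, and let $\gamma_i>0$ be continuous. If $u^i\ge\gamma_i\psi_+$ near $x_0$ for all $i$, then
\[
|\gamma(x_0)|_p\,|\nabla\psi(x_0)|\le q(x_0).
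\]
The same holds with both inequalities reversed.
\end{lemma}

\begin{proof}
Assume that $\nabla\psi(x_0)$ points along $e_n$, and blow up twice. By Proposition \ref{prop:basic}(f), the resulting global minimizer equals $x_n\Aa$ in $\{x_n>0\}$. It vanishes in $\{x_n<0\}$: in the first case by Proposition \ref{prop:conn}, because $\Aa\ne0$, and in the second by hypothesis. Hence $|\Aa|_p=1$. Now compare $q(x_0)a_i$ with $\gamma_i(x_0)|\nabla\psi(x_0)|$.
\end{proof}

\begin{lemma}\label{lem:improve}
There are $\rho,\e_0,\delta_0>0$ with the following property. Let $\uu$ be a minimizer in $B_1$ with $0\in\Gamma_\uu$, $q(0)=1$ and $|q-1|\le\delta_0\e$, where $\e\le\e_0$. If $\uu$ is $\e$-flat in direction $e$, then $\uu_{0,\rho}$ is $\rho^\beta\e$-flat in a direction $e'$ with $|e'-e|\le C\e$.
\end{lemma}

\begin{proof}
We fix $\rho$ at the end. Consider a sequence of counterexamples with $e=e_n$, $\e\to0$, $\|q-1\|_\infty=o(\e)$ and convergent exponents. We omit its index and pass to subsequences freely. Discard the components with $c_i=0$, and set
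\[
v^i=u^i/c_i,\qquad\tilde v^i=(v^i-x_n)/\e\quad\text{on }\overline{\Omega_\uu},\qquad\theta_i=\lim c_i^p .
\]
Then $|\tilde v^i|\le1$ and $\sum\theta_i=1$. By interior estimates, $|\nabla v^i-e_n|\le\frac12$ in $B_{7/8}\cap\{x_n\ge K\e\}$ for a large constant $K$. Moreover $\tilde v^i\to h^i$ in $C^2_{\rm loc}(B_1^+)$, where
\[
Lh^i:=\Delta h^i+(p-2)\partial_{nn}h^i=0 .
\]

{\bf Step 1:} \emph{The differences $h^i-h^l$ vanish on $\{x_n=0\}$.}
The function $z=v^i-v^l$ vanishes outside $\Omega_\uu$, and $|z|\le2\e$. Let $S=B_{7/8}\cap\{|x_n|\le K\e\}$ and $g=|\nabla v^i|+|\nabla v^l|$. Caccioppoli's inequality gives $\int_Sg^p\le C\e$. Take a cutoff $\eta\in C_c^\infty(B_{7/8})$ equal to $1$ in $B_{3/4}$, and test the difference of the two equations with $\eta^2z$:
\[
\int\eta^2g^{p-2}|\nabla z|^2\le C\int\eta\,g^{p-2}|\nabla z|\,|z|\,|\nabla\eta| .
\]
The part of the right side over $S$ is at most $C\e\int_Sg^{p-1}\le C\e^2$. Above $S$ we have $g\approx1$, and Young's inequality applies. So the left side is at most $C\e^2$. By H\"older's inequality,
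\[
\int_{S\cap B_{3/4}}|\nabla z|\le
\begin{cases}C\e\big(\int_Sg^{2-p}\big)^{1/2}\le C\e^{3/2},&p\le2,\\[2pt]
C\e^{2/p}|S|^{1-1/p}\le C\e^{1+1/p},&p\ge2.\end{cases}
\]
Thus $z/\e$ is bounded in $H^1(B_{3/4}\cap\{x_n>K\e\})$, and its trace on $\{x_n=K\e\}$ tends to zero in $L^1_{\rm loc}$. This proves the assertion.

Put $h=\sum\theta_ih^i$. By odd reflection, $h^i-h=x_nb^i$, where $b^i$ is smooth in $B_{2/3}$ with universal bounds. Note that $L(x_nb^i)=0$ and $\sum\theta_ib^i=0$.

{\bf Step 2:} \emph{The Neumann condition.}
Let $V^i=v^i/(1+\e b^i)$. On $\overline{\Omega_\uu}$,
\[
(V^i-x_n)/\e=\tilde v^i-x_nb^i+O(\e).
\]
Let $\underline h$ be the lower relaxed limit of $\min_i(V^i-x_n)/\e$, and $\overline h$ the upper relaxed limit of the maximum. They are defined in $B_{2/3}\cap\{x_n\ge0\}$ and equal $h$ where $x_n>0$.

Suppose that a quadratic polynomial $P$ with $LP>0$ touches $\underline h$ strictly from below at $\bar x\in\{x_n=0\}$. For suitable constants $t_\e\to0$, the function $\psi=x_n+\e(P+t_\e)$ touches $\min_iV^i$ from below, relative to $\overline{\Omega_\uu}$ and in a fixed ball around $\bar x$, at a point $x_\e\to\bar x$. Since
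\[
\Delta_p\big((1+\e b^i)\psi\big)=\e\,LP+o(\e)>0,
\]
we have $x_\e\in\Gamma_\uu$. In that ball, $\{\psi>0\}$ is connected, misses $\Gamma_\uu$ and meets $\Omega_\uu$, so it lies in $\Omega_\uu$. Hence $u^i\ge c_i(1+\e b^i)\psi_+$ near $x_\e$. Lemma \ref{lem:visc} gives
\[
\partial_nP(x_\e)+\sum_ic_i^pb^i(x_\e)\le o(1),
\]
and therefore $\partial_nP(\bar x)\le0$. The symmetric statement holds for $\overline h$.

It follows that the even reflection of $\underline h$ is a viscosity supersolution of $L$. Indeed, a strict subsolution touching it on the hyperplane can be symmetrized, and adding a small positive multiple of $x_n$ contradicts what we have just shown. Likewise the even reflection of $\overline h$ is a subsolution. The two agree almost everywhere, so the mean value inequalities for $L$ give $\overline h\le\underline h$. Hence $h$ extends to an even solution of $Lh=0$, and
\[
\sup_{\overline{\Omega_\uu}\cap B_{1/2}}|\tilde v^i-h-x_nb^i|\to0 .
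\]

{\bf Step 3:}
We have $h(0)=0$ because $0\in\Gamma_\uu$, and $\partial_nh(0)=0$. Let $e'$ be the unit vector along $e_n+\e\nabla h(0)$, and put $c_i'=c_i(1+\e b^i(0))$. Then $|\cc'|_p=1+o(\e)$. After normalizing $\cc'$, Taylor's formula gives
\[
|u^i/c_i'-x\cdot e'|\le C\rho^2\e\quad\text{in }\overline{\Omega_\uu}\cap B_\rho .
\]
As in Step 2, $B_\rho\cap\{x\cdot e'>C\rho^2\e\}\subset\Omega_\uu$. Thus $\uu_{0,\rho}$ is $C\rho\e$-flat. This is a contradiction if $\rho$ was chosen with $C\rho\le\rho^\beta$.
\end{proof}

\begin{theorem}\label{thm:eps}
For every local minimizer, $\cR_\uu$ is relatively open in $\Gamma_\uu$ and is locally a $C^{1,\beta}$ graph. Moreover, if $\uu_j\to\uu$ as in Proposition \ref{prop:basic}(d) and $\cS_{\uu_j}\ni x_j\to x$, then $x\in\cS_\uu$.
\end{theorem}

\begin{proof}
Suppose that $\uu\in\cM_\delta$ is $\e$-flat, where $\e$ is small and $\delta\ll\delta_0\e$. For $x\in\Gamma_\uu\cap B_{1/2}$, the map $\uu_{x,1/2}$ is $C\e$-flat. Since $q\in C^{0,\beta}$, Lemma \ref{lem:improve} can be iterated. So $\uu_{x,r}$ is $C\e r^\beta$-flat for all $r\le\frac12$, and the directions converge at the same rate. Hence these points are regular and $\Gamma_\uu\cap B_{1/4}$ is a $C^{1,\beta}$ graph. By Lemma \ref{lem:entry}, this applies to a rescaling at any regular point.

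In the second statement, suppose that $x\in\cR_\uu$. Along a diagonal subsequence with $r_j\to0$, the maps $(\uu_j)_{x_j,r_j}$ converge to a half-plane solution. Then $x_j$ is regular for large $j$, a contradiction.
\end{proof}

\section{Regularity of the free boundary}\label{sec:FB}

\begin{proposition}\label{prop:pack}
If $\uu\in\cM_0$, then $\cH^{n-2}(\cS_\uu)=0$.
\end{proposition}

\begin{proof}
Let $A^i$ be the Hessian of $|\cdot|^p$ at $\nabla u^i$. For a unit vector $e$ and a function $\xi\in C_c^\infty(\Omega_\uu\cap\{\nabla u^i\ne0\})$, define
\[
\cG_{i,e}(\xi)=-\int A^i\nabla(\partial_eu^i)_+\cdot\nabla\xi-\frac12\int A^i\nabla\xi\cdot\nabla\xi .
\]

{\bf Step 1:} \emph{If $e$ is fixed and $\xi_1,\dots,\xi_N$ have disjoint supports in $B_2$, then $\sum_l\cG_{i_l,e}(\xi_l)\le C$.}

Take $\eta\in C_c^\infty(B_4)$ equal to $1$ in $B_3$, and define $\uu_t$ by $\uu_t(x-t\eta(x)e)=\uu(x)$. All energies below are taken in $B_4$. Changing variables shows that $t\mapsto J(\uu_t)$ has bounded second derivative near $0$, where it is minimal. So $J(\uu_t)\le J(\uu)+Ct^2$.

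Let $\vv_t=\max(\uu,\uu_t)$, taken componentwise. We have
\[
J(\vv_t)+J(\min(\uu,\uu_t))\le J(\uu)+J(\uu_t),\qquad J(\min(\uu,\uu_t))\ge J(\uu).
\]
Hence $J(\vv_t)\le J(\uu)+Ct^2$. Form $\vv_t'$ by adding $t\xi_l$ to the $i_l$-th component of $\vv_t$, for every $l$. For small $t>0$ this is a competitor with the same positivity set, so $J(\vv_t)-J(\vv'_t)\le Ct^2$.

On the supports of the $\xi_l$, the quotient $(v_t^i-u^i)/t$ is uniformly Lipschitz and converges to $(\partial_eu^i)_+$. Expand $|\cdot|^p$ to second order around $\nabla u^i$. The first order term vanishes because $\Delta_pu^i=0$, and we obtain
\[
t^{-2}\big(J(\vv_t)-J(\vv'_t)\big)\to\sum_l\cG_{i_l,e}(\xi_l).
\]

{\bf Step 2:} \emph{There are $\kappa\in(0,1)$ and a finite set $\mathcal E$ of directions such that, whenever $\uu\in\cM_0$ and $0\in\cS_\uu$, we have $\cG_{i,e}(\xi)\ge\kappa$ for some $i$, some $e\in\mathcal E$ and some $\xi$ supported in $B_{1/\kappa}\cap\{d\ge\kappa\}$.}

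These $\uu$ form a compact family by Theorem \ref{thm:eps}. For fixed $(i,e,\xi)$, a strict lower bound on $\cG_{i,e}(\xi)$ is an open condition on $\uu$. So it suffices to find, for each such $\uu$, one triple with $\cG_{i,e}(\xi)>0$.

Let $u^i\not\equiv0$. Suppose that the direction of $\nabla u^i$ is locally constant on $\Omega_\uu\cap\{\nabla u^i\ne0\}$. Then $u^i$ is locally affine there. By continuity of $\nabla u^i$ and Proposition \ref{prop:conn}, it is affine in $\Omega_\uu$, which is therefore a half-space. The other components are linear by odd reflection, so $0$ is regular, contrary to assumption.

Hence there are $\bar x$ and $e$ such that $\nabla u^i(\bar x)\ne0$ and $\varphi=\partial_eu^i$ satisfies $\varphi(\bar x)=0$, $\nabla\varphi(\bar x)\ne0$. Near $\bar x$ we have $\rdiv(A^i\nabla\varphi)=0$. For a nonnegative bump $\xi$ at $\bar x$,
\[
-\int A^i\nabla\varphi_+\cdot\nabla\xi=\int_{\{\varphi=0\}}\xi\,\frac{A^i\nabla\varphi\cdot\nabla\varphi}{|\nabla\varphi|}\,d\cH^{n-1}>0 .
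\]
A small multiple of $\xi$ has the required property.

{\bf Step 3:}
Let $r_l=\kappa^{2l}$, and choose a maximal $r_l$-separated subset of $\cS_\uu\cap\overline B_1$, with $N_l$ points. At each such point $x$, apply Step 2 to $\uu_{x,\kappa r_l/2}$. Scaling back gives a function $\xi$ supported in $B_{r_l/2}(x)\cap\{d\ge r_{l+1}/2\}$ with $\cG_{i,e}(\xi)\ge cr_l^{n-2}$. All these supports, over all $x$ and $l$, are disjoint. Step 1, used once for each $e\in\mathcal E$, gives
\[
\sum_{l\ge1}N_lr_l^{n-2}\le C .
\]
So $N_lr_l^{n-2}\to0$ and $\cH^{n-2}(\cS_\uu\cap\overline B_1)=0$. Rescaling completes the proof.
\end{proof}

The next lemma is a compactness argument of a type attributed to Almgren; see the discussion in \cite{DNY}.

\begin{lemma}\label{lem:cover}
Suppose that $\cH^s(\cS_\uu)=0$ for all $\uu\in\cM_0(p_*)$. Then there is $\eta>0$ such that the following holds for every local minimizer with $|p-p_*|<\eta$. If $s=0$, then $\cS_\uu=\emptyset$. If $s>0$, then $\cS_\uu$ has upper Minkowski dimension at most $s-\eta$ on compact sets.
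\end{lemma}

\begin{proof}
For $s=0$, blow up at singular points, let $p\to p_*$, and use Theorem \ref{thm:eps}.

Let $s>0$. For each $\uu\in\cM_0(p_*)$, cover $\cS_\uu\cap\overline B_1$ by finitely many open balls with radii $r_l<\frac14$ and $\sum(2r_l)^s<\frac12$. By Theorem \ref{thm:eps}, the same balls cover $\cS_\vv\cap\overline B_1$ if $\vv\in\cM_\delta(p)$ is close to $\uu$ and $\delta$, $|p-p_*|$ are small. By compactness, finitely many such covers serve for all $\vv\in\cM_\delta(p)$. For small $\eta$, each of them satisfies $\sum(2r_l)^{s-\eta}\le1$.

Recenter the balls at singular points, doubling their radii. We conclude that, for a local minimizer, a singular point $x$ in a compact set and small $r$, the set $\cS_\uu\cap\overline B_r(x)$ is covered by balls centered on $\cS_\uu$ with radii $\rho_l\in[cr,r/2]$ and $\sum\rho_l^{s-\eta}\le r^{s-\eta}$. Repeat this in every ball whose radius exceeds $\e$. The final radii lie in $[c\e,\e]$, so there are at most $C\e^{\eta-s}$ balls.
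\end{proof}

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and let $\uu$ be a local minimizer of $J$.
\begin{enumerate}[(i)]
\item For each $K\Subset\Omega$, the set $\Omega_\uu$ is NTA, with a constant $M(n,m,p)$, in all sufficiently small balls centered on $\Gamma_\uu\cap K$.
\item $\cR_\uu$ is relatively open in $\Gamma_\uu$ and is locally a $C^{1,\beta}$ graph.
\item If $n=2$, then $\cS_\uu=\emptyset$. If $n\ge3$, then $\cS_\uu$ has upper Minkowski dimension at most $n-2-\eta$ on compact sets, where $\eta=\eta(n,m,p)>0$.
\item If $n\le6$ and $|p-2|<\e_0(n,m)$, then $\cS_\uu=\emptyset$. If $n\ge7$, $\e>0$ and $|p-2|<\e_0(n,m,\e)$, then the dimension in (iii) is at most $n-7+\e$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (i) and (ii) follow from Theorems \ref{thm:NTA} and \ref{thm:eps}. Part (iii) follows from Proposition \ref{prop:pack} and Lemma \ref{lem:cover} with $s=n-2$.

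For (iv), let $n^*$ be the least dimension in which the scalar problem with $p=2$ has a singular minimizing cone. By \cite{CSY}, the singular set of the system with $p=2$ is empty if $n<n^*$, and has Hausdorff dimension at most $n-n^*$ otherwise. By \cite{DJ,OAI}, $n^*=7$. Apply Lemma \ref{lem:cover} with $p_*=2$.
\end{proof}

Only part (iv) depends on the preprint \cite{OAI}. Using \cite{JS} instead gives (iv) with $4$ and $5$ in place of $6$ and $7$.

\section{A singular minimizer in dimension six}\label{sec:cone}

In this section $k=p-1$ is large, $Q^p=k$, and constants do not depend on $k$. Put
\[
c_*=2\pi/\sqrt5=2.8099\ldots,\qquad\ell=14/5<c_* .
\]

\subsection{The cone}
We consider functions on $\bR^6$ that depend only on $\rho=|(x_1,\dots,x_5)|$ and $x_6$. Let $\vartheta(T)$ and $s(T)$, $T\in\bR$, solve
\begin{equation}\label{eq:ode}
\vartheta'=\frac4{(1+T\tan\vartheta)(1+kT^2)+4(1+T^2)},\qquad(\log s)'=T\vartheta',\qquad\vartheta(0)=0 .
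\end{equation}
Since $0<\vartheta'\le4/(5+kT^2)$, the solution is global and odd, and it has a limit $\vartheta_0\le c_*/\sqrt k$ at $+\infty$. Substituting $T=T'/\sqrt k$ and using dominated convergence gives $\sqrt k\,\vartheta_0\to c_*$. Also $T\vartheta'=O(T^{-2})$ for fixed $k$, so we may normalize $s(\pm\infty)=1$. Then $s\le1$.

In the $(\rho,x_6)$-plane put $\nu=(\cos\vartheta,-\sin\vartheta)$ and $\tau=(\sin\vartheta,\cos\vartheta)$. Because $\vartheta'<1/(1+T^2)$, the formula
\[
(\rho,x_6)=X\nu(T)+\zeta\tau(T),\qquad T=\zeta/X,\quad X>0,
\]
parametrizes the region $\{\rho>|x_6|\tan\vartheta_0\}$. Define $U=sX$ in this region and $U=0$ elsewhere. The system \eqref{eq:ode} is regular in the variable $1/T$ at infinity, so $U$ is smooth up to $\Gamma_U\setminus\{0\}$ from the positive side.

The second equation in \eqref{eq:ode} gives $\nabla U=s\nu$. Thus $U$ is one-homogeneous and $|\nabla U|=1$ on $\Gamma_U\setminus\{0\}$. Writing subscripts for directional derivatives, we have $\vartheta_\nu=-T\vartheta_\tau$ by homogeneity, and
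\begin{equation}\label{eq:frame}
X_\nu=1-\zeta\vartheta_\nu,\qquad\zeta_\nu=X\vartheta_\nu,\qquad X_\tau=-\zeta\vartheta_\tau,\qquad\zeta_\tau=1+X\vartheta_\tau .
\end{equation}
It follows that the first equation in \eqref{eq:ode} is equivalent to
\begin{equation}\label{eq:pharm}
(1+kT^2)\vartheta_\tau=\frac4{X+\zeta\tan\vartheta}=\frac{4\cos\vartheta}\rho .
\end{equation}
Since $\rdiv\nu=-\vartheta_\tau+4\cos\vartheta/\rho$ and $(\log s)_\nu=-T^2\vartheta_\tau$, this says that $\rdiv(s^k\nu)=0$. So $U$ is $p$-harmonic in $\Omega_U$.

We use the coordinates $t=X/\sqrt k\ge0$ and $\zeta$, and set
\[
r=\sqrt{5t^2+\zeta^2},\qquad D=\partial_t-\frac{4t\zeta}{t^2+\zeta^2}\,\partial_\zeta,\qquad Z=\frac{r^2}{t^2+\zeta^2}\,\partial_\zeta .
\]
Then $Dr=rt/(t^2+\zeta^2)$ and $Zr=r\zeta/(t^2+\zeta^2)$.

\begin{lemma}\label{lem:asym}
Uniformly in $\Omega_U$, as $k\to\infty$,
\[
\sqrt k\,\partial_\nu=D+O(1/k),\qquad\partial_\tau=Z+O(1/k),\qquad\frac{\rdiv(s^k\tau)}{s^k}=\frac{4Zr}r+O\Big(\frac1{kr}\Big),
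\]
where the first two errors refer to the coefficients of $\partial_t$ and $\partial_\zeta$. Moreover,
\begin{equation}\label{eq:sk}
1\le s^{-k}\le\Big(1+(1+o(1))\frac{kt}{c_*r}\Big)^4 .
\end{equation}
In particular $s\to1$ uniformly.
\end{lemma}

\begin{proof}
Let $\omega=X/(X+\zeta\tan\vartheta)\in(0,1]$. Then $(1-\omega)t=\omega\zeta\tan\vartheta/\sqrt k=O(|\zeta|/k)$. By \eqref{eq:pharm},
\[
\sqrt k\,\vartheta_\tau=\frac{4\omega t}{t^2+\zeta^2},\qquad k\,\vartheta_\nu=-\frac{4\omega\zeta}{t^2+\zeta^2}.
\]
The first two assertions follow from \eqref{eq:frame}. For $M=\rho^4s^k$ we have $\sqrt k(\log M)_\nu=\sqrt k\,\vartheta_\tau$ and
\[
(\log M)_\tau=\frac{4\omega\zeta}{t^2+\zeta^2}+\frac{4(1-\omega)}\zeta=\frac{4\zeta}{t^2+\zeta^2}+\frac{4(1-\omega)t^2}{\zeta(t^2+\zeta^2)} .
\]
The third assertion follows, since $s^{-k}\rdiv(s^k\tau)=(\log M)_\tau+\vartheta_\nu$.

These formulas also give $|\nabla_{t,\zeta}\log(M/r^4)|\le C/(kr)$. At $t=0$ we have $M=r^4\sin^4\vartheta_0$. Hence
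\[
M=r^4\sin^4\vartheta_0\,\big(1+O(t/(kr))\big).
\]
Together with $\rho\le\sqrt k\,t+r\sin\vartheta_0$, this proves \eqref{eq:sk}.
\end{proof}

\subsection{Minimality}
The following statement does not involve $k$. It is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:cal}
There are one-homogeneous $C^1$ functions $A,B$ of $(t,\zeta,w)$, defined for $t\ge0$, $r>0$, $w\in\bR$ and vanishing at $w=0$, with the following properties. Put
\[
\mu=1+A_w,\qquad j=B_w,\qquad H=\mu\log\mu-\mu+1+\frac{j^2}{2\mu},\qquad\cD=DA+ZB+\frac{4Zr}rB .
\]
Let $h=|w|/r$. Let $N=\min(h,1)^2$ for $w\ge0$, and $N=h^2+h^5$ for $w\le0$.
\begin{enumerate}[(i)]
\item $0\le\mu\le C(1+h)^4$. Where $\mu=0$ we have $j=0$, and we set $H=1$.
\item $\cD+H\le-cN$.
\item $|\nabla_{t,\zeta}A|+|\nabla_{t,\zeta}B|+|B|/r\le CN$.
\item If $w\ge0$, then $\mu=(1-h/\ell)_+^4$.
\item There is $\delta>0$ such that $\mu\ge(1+(1+\delta)h/c_*)^4$ whenever $w<0$ and $t\le\delta|w|$.
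\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:cone}
There is $p_0$ such that, for every $p\ge p_0$, the function $U$ is a global minimizer in $\bR^6$, singular at the origin. Consequently, for all $p\ge p_0$, $m\ge1$ and $n\ge6$, there is a global minimizer whose singular set is a subspace of dimension $n-6$.
\end{theorem}

\begin{proof}
Write $e(u)=\frac1p|\nabla u|^p+\frac kp\chi_{\{u>0\}}$. Let $u\ge0$ be any competitor, not necessarily symmetric, with $u-U\in W^{1,p}$ compactly supported. We show that $\int(e(u)-e(U))\ge0$.

{\bf Step 1:} \emph{The positivity set of $U$.}
In $\Omega_U$ put $w=\sqrt k(u-U)\ge-skt$, and evaluate $A,B,\mu,j$ at $(t,\zeta,w)$. Define
\[
W=s^k\Big(\frac{A+w}{\sqrt k}\,\nu+\frac Bk\,\tau\Big),\qquad Y=s^k\Big(\mu\nu+\frac j{\sqrt k}\,\tau\Big).
\]
For fixed $k$, the field $W$ is a Lipschitz function of $(x,w)$ on this range of $w$, by Lemma \ref{lem:cal}. It vanishes where $u=U$. Since $\rdiv(s^k\nu)=0$,
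\[
\rdiv W=Y\cdot\nabla(u-U)+\frac{s^k}k\cD_k,\qquad\cD_k=\sqrt k\,\partial_\nu A+\partial_\tau B+\frac{\rdiv(s^k\tau)}{s^k}B,
\]
where the derivatives in $\cD_k$ are taken at fixed $w$. Young's inequality $\frac1p|\nabla u|^p\ge Y\cdot\nabla u-\frac kp|Y|^{p/k}$ gives
\begin{equation}\label{eq:young}
\frac1p|\nabla u|^p-\frac1p|\nabla U|^p\ge\rdiv W-\frac{s^k}k(\cD_k+sH_k),
\end{equation}
where
\[
H_k=k\Big[\frac kp\Big(\mu^2+\frac{j^2}k\Big)^{p/(2k)}-\mu+\frac1p\Big].
\]
As $p\le2k$,
\[
H_k\le k\int_1^\mu(\xi^{1/k}-1)\,d\xi+\mu^{1/k}\frac{j^2}{2\mu}\le\max(1,\mu^{1/k})\,H .
\]
For $w\ge0$ we have $\mu\le1$. For $w<0$ we have $h\le k$, so $\mu\le Ck^4$. Thus $sH_k\le(1+o(1))H$. Properties (ii) and (iii) imply $H\le CN$, and Lemma \ref{lem:asym} with (iii) gives $|\cD_k-\cD|\le CN/k$. So (ii) yields $\cD_k+sH_k\le0$ for large $k$. Consequently
\begin{equation}\label{eq:point}
e(u)-e(U)\ge\rdiv W
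\end{equation}
almost everywhere in $\Omega_U\cap\{u>0\}$.

On $\Omega_U\cap\{u=0\}$ we have $\nabla u=0$ almost everywhere, so the two sides of \eqref{eq:young} differ by $\frac kp|Y|^{p/k}$. Here $|w|=skt$. For large $k$, property (v) and \eqref{eq:sk} give $|Y|\ge s^k\mu\ge1$. This compensates for the missing volume term, so \eqref{eq:point} holds here as well.

On $\Gamma_U$ we have $s=1$, $r=|x|$ and $w=\sqrt k\,u\ge0$, and $\nu$ is the inner normal. Integrating \eqref{eq:point} and using (iv), we get
\begin{equation}\label{eq:in}
\int_{\Omega_U}\big(e(u)-e(U)\big)\ge-\int_{\Gamma_U}\int_0^u(1-\xi/d_0)_+^4\,d\xi\,d\cH^5,\qquad d_0=\frac{\ell|x|}{\sqrt k}.
\end{equation}

{\bf Step 2:} \emph{The zero set of $U$.}
Up to a null set, $\{U=0\}$ is the disjoint union of the normal segments $x-y\nu$, where $x\in\Gamma_U$ and $0<y<L=|x|\tan\vartheta_0$. The volume element is $a^4\,dy\,d\cH^5$, with $a=1-y/L$. Since $d_0/L\to\ell/c_*<1$, we have $d_0/L\le k/p$ for large $k$.

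On one such segment let
\[
G(y,u)=\int_0^u(a-\xi/d_0)_+^4\,d\xi,\qquad\lambda=\Big(1-\frac u{ad_0}\Big)_+^4\in[0,1].
\]
Then $G_u=a^4\lambda$ and $-G_y=a^4(1-\lambda)d_0/L$. Where $u>0$, Young's inequality gives
\[
-\frac d{dy}G(y,u)\le a^4\Big(\frac1p|\nabla u|^p+\frac kp\lambda^{p/k}+\frac{d_0}L(1-\lambda)\Big)\le a^4e(u).
\]
Where $u=0$, the left side vanishes almost everywhere. Since $G(L,\cdot)=0$, integration gives
\[
\int_{\{U=0\}}e(u)\ge\int_{\Gamma_U}\int_0^u(1-\xi/d_0)_+^4\,d\xi\,d\cH^5 .
\]
Adding this to \eqref{eq:in} proves that $U$ is a minimizer. It is its own blow-up at the origin, and it is not a half-plane solution.

{\bf Step 3:}
By Fubini's theorem, $U(x_1,\dots,x_6)$ is a minimizer in $\bR^n$ for $n\ge6$. Let $a_i\ge0$ with $|\Aa|_p=1$. If $\vv$ is a competitor for $U\Aa$, then $|\vv|_p$ is a competitor for $U$, and $|\nabla|\vv|_p|^p\le\sum|\nabla v^i|^p$. So $U\Aa$ is a minimizer. Its singular set is $\{0\}\times\bR^{n-6}$.
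\end{proof}

\appendix
\section{Construction of the calibration}\label{sec:app}

We prove Lemma \ref{lem:cal}. The functions $A$ and $B$ are built separately for the two signs of $w$. In both cases they vanish to second order at $w=0$, so they fit together in $C^1$.

\subsection{The case $w\ge0$}
Put $a=4/\ell=10/7$, $\xi=w/(\ell r)$ and $\mu=(1-\xi)_+^4$. Define
\[
G(\xi)=16\int_0^\xi\theta(1-\theta)_+^3\,d\theta,\qquad A=\int_0^w(\mu-1)\,dw',\qquad B=-\frac3{2a^2}\,\zeta\,G(\xi).
\]
Since $G\approx N$ and $\partial A/\partial r=G/a$, properties (i), (iii) and (iv) are immediate. For (ii), write
\[
y=t/r\in[0,1/\sqrt5],\qquad S=\zeta^2/r^2=1-5y^2,\qquad R=(t^2+\zeta^2)/r^2=S+y^2 .
\]
We have $Dr=y/R$, $\zeta Zr/r=S/R$ and $Z\zeta+4\zeta Zr/r=5$. With $\Lambda=\mu\log\mu-\mu+1$ and $K=2G-\xi G'$, this gives
\[
-a^2R(\cD+H)=\Big(\frac32(5R-2S)-ay\Big)G+\frac32SK-a^2R\Lambda-18RS\,\xi^2(1-\xi)_+^2 .
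\]
For $0\le\xi<1$ we have $G-8\xi^2(1-\xi)^2=4\xi^4-\frac{16}5\xi^5\ge0$, and
\[
(\Lambda-G)'=16(1-\xi)^3\big(-\log(1-\xi)-\xi\big)\le8\xi^2(1-\xi)^2=K'/6 .
\]
All these functions are constant for $\xi\ge1$. Hence $\Lambda\le G+K/6$ and $0\le K\le2G$. Since $a^2/6<3/2$, it follows that
\[
\frac32SK-a^2R\Lambda\ge-a^2RG-\frac{a^2}3y^2G .
\]
Using $45y^4\le9y^2$, we conclude that
\begin{align*}
-a^2R(\cD+H)&\ge\Big[\frac94-a^2-ay+\Big(\frac{21}4+\frac{11}3a^2\Big)y^2-45y^4\Big]G\\
&\ge\big[0.2-1.43\,y+3.7\,y^2\big]G\ \ge\ G/20 .
\end{align*}
This proves (ii).

\subsection{The case $w\le0$}
Write $\sqrt5\,t=r\cos\phi$ and $\zeta=r\sin\phi$ with $|\phi|\le\pi/2$. Put $b_0=-4\phi/\sqrt5$ and $z=\zeta+tb_0$. One computes $Dz=b_0$, $Zz=1$ and $Zb_0=-4Dr/r$. So $(t,z)$ are coordinates on the punctured half-plane, in which $D=\partial_t+b_0\partial_z$ and $Z=\partial_z$. Moreover $\partial_t(r^4)+\partial_z(r^4b_0)=0$, and therefore
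\begin{equation}\label{eq:lab}
r^4\cD=\partial_t(r^4A)+\partial_z\big(r^4(b_0A+B)\big).
\end{equation}
We obtain $A$ and $B$ from a foliation, which is written down by a Legendre transform.

{\bf Step 1:} \emph{The foliation.}
Let $\gamma=0.77$, so that
\begin{equation}\label{eq:gamma}
5\gamma^2<3,\qquad\frac{\gamma\pi}2\tanh\frac{\gamma\pi}2=1.011\ldots>1.01 .
\end{equation}
For $\lambda\ge0$ put
\[
F(\sigma,b)=\frac4{\sqrt5}\big(\varrho\cos\psi+\lambda\varrho^{-3}\cosh\gamma\psi\big),\qquad\varrho=e^{\sigma/4},\quad\psi=-\frac{\sqrt5}4b,\quad|\psi|\le\frac\pi2 .
\]
Given $t\ge0$ and $z$, we solve $t=F_\sigma$, $z=tb+F_b$ for $(\sigma,b)$. Explicitly,
\begin{equation}\label{eq:leg}
\sqrt5\,t=\varrho\cos\psi-3\lambda\varrho^{-3}\cosh\gamma\psi,\qquad z=tb+\varrho\sin\psi-\gamma\lambda\varrho^{-3}\sinh\gamma\psi .
\end{equation}
For $\lambda=0$ the solution is $(\varrho,\psi)=(r,\phi)$. At fixed $\lambda$,
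\[
\begin{pmatrix}dt\\dz-b\,dt\end{pmatrix}=P\begin{pmatrix}d\sigma\\db\end{pmatrix},\qquad P=\begin{pmatrix}F_{\sigma\sigma}&F_{\sigma b}\\F_{\sigma b}&F_{bb}+F_\sigma\end{pmatrix}.
\]
Here $F_{\sigma\sigma}\ge0$ and
\[
\tr P=\frac{5\gamma^2-3}{4\sqrt5}\,\lambda\varrho^{-3}\cosh\gamma\psi\le0 .
\]
Hence $\det P\le-F_{\sigma\sigma}^2-F_{\sigma b}^2<0$.

Let $\lambda>0$. For each $|\psi|<\pi/2$, the first equation in \eqref{eq:leg} determines $\varrho$. Along this curve $dz/db=\det P/F_{\sigma\sigma}<0$, and $z\to\pm\infty$ as $\psi\to\pm\pi/2$. So \eqref{eq:leg} has a unique solution. By the implicit function theorem it is smooth in $(t,z,\lambda)\ne0$, up to $t=0$ and $\lambda=0$.

The system is invariant when $t,z,\varrho,\lambda^{1/4}$ are multiplied by a common factor, and the parameter set $\{\varrho=1,\ t\ge0\}$ is compact. It follows that
\[
\varrho\approx r+\lambda^{1/4},\qquad-\det P\approx\varrho^2 .
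\]
Define $v_\lambda(t,z)=t(\sigma-b^2/2)+zb-F$. This expression is stationary in $(\sigma,b)$, so
\[
\partial_tv_\lambda=\sigma-\frac{b^2}2,\qquad\partial_zv_\lambda=b,\qquad\partial_\lambda v_\lambda=-\frac4{\sqrt5}\varrho^{-3}\cosh\gamma\psi .
\]
Thus $w=v_\lambda-v_0$ is one-homogeneous in $(t,z,\lambda^{1/4})$ and decreases from $0$ to $-\infty$ as $\lambda$ increases. Also $|w|\approx\lambda\varrho^{-3}$ and $\varrho\approx r+|w|$. We may therefore regard $\varrho$ and $b$ as functions of $(t,z,w)$, and set
\[
\mu=(\varrho/r)^4,\qquad j=\mu(b-b_0),\qquad A=\int_0^w(\mu-1)\,dw',\qquad B=\int_0^wj\,dw' .
\]

{\bf Step 2:} \emph{Estimates.}
Clearly $\mu\approx(1+h)^4$ and $|j|\le C\mu$, which gives (i). By homogeneity, the derivatives of $(\sigma,b)$ in $(t,z)$ at fixed $\lambda$ are $O(1/\varrho)$, and so are the derivatives in $w$. Also $|\nabla(v_\lambda-v_0)|\le C\log(2+h)$. So at fixed $w$ the $(t,z)$-derivatives of $(\sigma,b)$ are $O(1/r)$, and
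\[
|\nabla\mu|+|\nabla j|\le C(1+h)^4/r .
\]
For $h\le1$ we gain a factor $h$ in the bounds for $\nabla\mu$, $\nabla j$ and $j$, because $\mu-1$ and $j$ are smooth and vanish at $w=0$. Integration in $w$ gives (iii).

Next, \eqref{eq:lab} and the definition of $H$ give
\begin{align*}
\partial_w(r^4\cD)&=\partial_t(e^\sigma)+\partial_z(e^\sigma b)\qquad\text{(derivatives at fixed $w$)},\\
\partial_w(r^4H)&=\partial_w(e^\sigma)\,\partial_t(v_\lambda-v_0)+\partial_w(e^\sigma b)\,\partial_z(v_\lambda-v_0).
\end{align*}
By the chain rule, their sum is $\partial_t(e^\sigma)+\partial_z(e^\sigma b)$ taken at fixed $\lambda$. This equals
\[
e^\sigma\tr P^{-1}=\varrho^4\,\frac{\tr P}{\det P}\approx|w|\varrho^2 .
\]
Integrating from $w$ to $0$, we obtain
\begin{equation}\label{eq:almost}
\cD+H\le-c(h^2+h^4).
\end{equation}

{\bf Step 3:} \emph{Proof of (v).}
At $t=0$ we have $v_0=-c_*r$ and, by \eqref{eq:leg}, $v_\lambda=-\frac4{\sqrt5}\varrho E(\psi)$, where
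\[
E(\psi)=\psi\sin\psi+\cos\psi+\tfrac13(1-\gamma\psi\tanh\gamma\psi)\cos\psi .
\]
Since $(\tanh x)/x$ decreases for $x>0$, \eqref{eq:gamma} gives $\gamma\psi\tanh\gamma\psi\ge1.01\,(2\psi/\pi)^2$. The product formula for the cosine gives $1-(2\psi/\pi)^2\le\frac4\pi\cos\psi$. Hence
\[
E\le E_1-c\,\psi^2\cos\psi,\qquad E_1=\psi\sin\psi+\cos\psi+\frac4{3\pi}\cos^2\psi .
\]
The function $E_1$ is even, $E_1(\pi/2)=\pi/2$, and $E_1'=(\psi-\frac8{3\pi}\sin\psi)\cos\psi>0$ on $(0,\pi/2)$. Therefore $E\le\pi/2-c\cos\psi$.

At $t=0$ we also have $\varrho\cos\psi\approx\lambda\varrho^{-3}\approx|w|$. Thus
\[
|w|=v_0-v_\lambda\le c_*(\varrho-r)-c|w|\qquad\text{at }t=0 .
\]
The quotient $(\varrho-r)/|w|$ is homogeneous of degree zero. It extends continuously to the compact set $\{r+|w|=1\}$, including $w=0$ and $r=0$. So it is at least $(1+\delta)/c_*$ when $t\le\delta|w|$, for some $\delta>0$. This is (v).

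{\bf Step 4:} \emph{The term $h^5$.}
Finally, add $-\e h^5(t,\zeta)$ to $(A,B)$. Since
\[
D(tr^{-5})+Z(\zeta r^{-5})+\frac{4Zr}r\,\zeta r^{-5}=r^{-5},
\]
this lowers $\cD$ by exactly $\e h^5$. It does not decrease $\mu$, and it changes $\mu$ and $j$ by $O(\e h^4)$. So (i), (iii) and (v) persist, and $H$ changes by at most $C\e h^4\log(2+h)$. For $h\ge h_0$, with $h_0$ independent of $\e$, this error is at most $\e h^5/2$. For $h\le h_0$ it is absorbed by \eqref{eq:almost} if $\e$ is small. This proves (ii) and completes the proof of Lemma \ref{lem:cal}. \qed

\end{document}
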